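\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem \ref{thm:comparison}}
\newtheorem*{thmB}{Theorem \ref{thm:bound}}
\newtheorem*{thmC}{Theorem \ref{thm:main}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bU}{\mathbf U}
\newcommand{\bW}{\mathbf W}
\newcommand{\bR}{\mathbf R}
\newcommand{\bD}{\mathbf D}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
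\newcommand{\Xan}{\mathbf X^{\mathrm{an}}}
\newcommand{\Ht}{H_{\mathrm{trop}}}
\newcommand{\et}{\text{\rm\'et}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\CH}{CH}

\title{Torsion in tropical cohomology and maximal degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the tropicalizations of an arbitrary projective variety see all of its cohomology once finite coefficients are used. In the limit over all projective embeddings, tropical cohomology with coefficients in $\Z/m$ is the second page of a spectral sequence converging to \'etale cohomology. Nothing is assumed about the variety, its reduction, or its tropicalizations.

We deduce a purely tropical criterion for maximal degeneracy, valid in every dimension. If the $\ell$-primary torsion in the tropical cohomology of a smooth projective family is bounded for one prime $\ell$, then the limit mixed Hodge structure is Hodge--Tate, and the Hodge numbers of the fibers are the ranks of the intersection pairings on a single tropicalization.

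We prove the converse for curves and surfaces, which answers a question of Aksnes, Amini, Piquerez and Shaw in these dimensions. In higher dimensions the converse follows from the Hodge and Kimura conjectures, and it implies the Hodge conjecture for varieties with Hodge--Tate cohomology.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Overview}

Tropical cohomology was designed to read Hodge numbers from polyhedra. Itenberg, Katzarkov, Mikhalkin and Zharkov proved that it does so for a family of complex projective varieties with a locally matroidal tropicalization \cite{IKMZ}. Aksnes, Amini, Piquerez and Shaw extended this to families whose tropicalization is a tropical homology manifold and whose special fiber has wundersch\"on strata \cite[Theorem 7.1]{AAPS}, and Mikami has allowed more general toric ambient spaces \cite{Mik26}. These hypotheses force the family to be \emph{maximally degenerate}: its limit mixed Hodge structure is Hodge--Tate in every degree \cite{Del97}. The authors of \cite{AAPS} ask for which varieties the cohomology can be recovered from the tropicalization, and whether maximal degeneracy has a tropical characterization \cite[Sections 1 and 8.4]{AAPS}. For curves, Jell showed that maximal degeneracy is equivalent to the existence of a smooth tropicalization \cite{Jel20}.

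We approach both questions with integer coefficients. The part of the cohomology which rational tropical cohomology misses turns out to be stored in the torsion.

Let $K$ be an algebraically closed field with a real valuation, possibly trivial, and residue field $k$. Let $\bX$ be a projective variety over $K$. Each projective embedding of $\bX$ has a compact tropicalization $Z$, with tropical cohomology groups $H^{p,q}(Z;A)$ for every abelian group $A$. The tropicalizations form an inverse system, and following Jell \cite{Jel22} we put
\[
\Ht^{p,q}(\bX;A)=\varinjlim_Z H^{p,q}(Z;A).
\]
These groups depend only on the polyhedral spaces $Z$ and the linear projections between them. The integral structure is specified in Section~\ref{sec:integral}.

\begin{thmA}
Let $\bX$ be any projective variety over $K$, and let $m$ be invertible in $k$. There is a natural multiplicative spectral sequence
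\[
E_2^{q,p}=\Ht^{p,q}(\bX;\Z/m)(-p)\ \Longrightarrow\ H^{p+q}_{\et}(\bX,\Z/m).
\]
\end{thmA}

In particular, for each prime $\ell$ invertible in $k$, all sufficiently fine tropicalizations satisfy $\sum_{p+q=n}\dim H^{p,q}(Z;\F_\ell)\geq \dim H^n_{\et}(\bX,\F_\ell)$. This applies, for example, to a curve or a K3 surface with good reduction, and to singular varieties.

Now let $\bX$ be an algebraic family of smooth connected complex projective varieties $\bX_t$ of dimension $d$ over a punctured disk, viewed as a variety over the algebraic Puiseux series. We call $\bX$ simply a \emph{family}. For a tropicalization $Z$, let $r^{p,q}(Z)$ be the rank of the intersection pairing
\[
H^{p,q}(Z;\Q)\times H^{d-p,d-q}(Z;\Q)\longrightarrow\Q.
\]
If $Z$ satisfies Poincar\'e duality, this is the dimension of $H^{p,q}(Z;\Q)$.

\begin{thmB}
Every tropicalization $Z$ of a family $\bX$ satisfies $r^{p,q}(Z)\leq h^{p,q}(\bX_t)$. If equality holds for all $p,q$, then $\bX$ is maximally degenerate.
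\end{thmB}

Our main theorem obtains equality from a condition that involves only the tropicalizations. To state its converse part, say that a semistable model satisfies (H) if the closed strata of its special fiber have finite dimensional Chow motives in the sense of Kimura \cite{Kim05}, and the Hodge conjecture holds for the product of any two of them. Conjecturally (H) always holds.

\begin{thmC}
For a family $\bX$ of dimension $d$, consider the following statements.
\begin{enumerate}
\item The torsion subgroup of $\Ht^{\bullet,\bullet}(\bX;\Z)$ has finite exponent.
\item For some prime $\ell$, its $\ell$-primary part has finite exponent.
\item Some tropicalization $Z$ satisfies $r^{p,q}(Z)=h^{p,q}(\bX_t)$ for all $p,q$.
\item The family is maximally degenerate.
\end{enumerate}
Then $(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)$. The four statements are equivalent if $d\leq2$, and for any $d$ if some semistable model satisfies {\rm(H)}. If $\Ht^{\bullet,\bullet}(\bX;\Z)$ has no $\ell$-torsion, then $\dim\Ht^{p,q}(\bX;\F_\ell)=h^{p,q}(\bX_t)$ for all $p,q$.
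\end{thmC}

Thus, in any dimension, a family which is not maximally degenerate has tropical cohomology classes of every prime power order, which keep that order in all finer tropicalizations.

The implication $(4)\Rightarrow(1)$ for $d=2$ uses Bloch's conjecture on surfaces of geometric genus zero. It is proved in \cite{BKL} for surfaces not of general type, and in general in the recent preprint \cite{OAI}. The other implications do not use it. For $d\geq3$ we do not prove $(4)\Rightarrow(1)$ unconditionally. Proposition~\ref{prop:hodge} shows that doing so would prove the Hodge conjecture for all varieties with $h^{p,q}=0$ for $p\neq q$.

\smallskip
Several earlier ideas enter the proofs. The case $p=0$ of the comparison with weights is due to Berkovich \cite{Ber00}. Liu related rational tropical forms on Berkovich spaces to Milnor $K$-theory and to the top weight part of de Rham cohomology sheaves \cite{Liu}. Mikami introduced rational tropical $K$-groups and used them to compute tropical cohomology over trivially valued fields \cite{Mik20a,Mik20b}. Our groups $T^p(L)$ are an integral version of these. The use of the norm residue theorem to control the integral cohomology of complex function fields comes from Colliot-Th\'el\`ene--Voisin \cite{CTV} and de Jeu--Lewis \cite{dJL}. For smooth constant families, Theorem~\ref{thm:comparison} recovers the Bloch--Ogus spectral sequence \cite{BO}.

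\section{Preliminaries}

\subsection{Tropical cohomology with integer coefficients}\label{sec:integral}

Write $\Xan$ for the Berkovich space of $\bX$ over the completion of $K$. A nonempty finite set of closed embeddings of $\bX$ in projective spaces gives a map $\pi$ from $\Xan$ to a product of tropical projective spaces. Its image $Z$ is a \emph{tropicalization} of $\bX$. By the Segre map, it is also the tropicalization of a single embedding. A larger set of embeddings gives a \emph{finer} tropicalization, which projects onto $Z$.

For $z\in Z$, let $M(z)$ be the lattice of Laurent monomials, of degree zero in each factor, in the coordinates which are finite at $z$. An element of $\bigwedge^pM(z)$ is a constant $p$-form on all the strata near $z$. We say that a constant form \emph{vanishes on} a set if it restricts to zero on each polyhedron contained in that set. Let $\Omega^p_Z$ be the sheaf whose stalk at $z$ is $\bigwedge^pM(z)$ modulo the forms vanishing on a neighborhood of $z$ in $Z$. Its stalks are torsion free. We set
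\[
H^{p,q}(Z;A)=H^q(Z,\Omega^p_Z\otimes A).
\]
This is the integral structure of \cite{GS,Jel22}. The sheaf $\Omega_Z^p$ agrees with the sheaf $\mathcal F^p$ of \cite{IKMZ} after tensoring with $\Q$, and integrally if $Z$ is locally matroidal. In general it has finite index in $\mathcal F^p$, and the distinction matters here.

The groups vanish if $p$ or $q$ exceeds $d=\dim\bX$. If $\bX$ is irreducible, the fundamental class of $Z$ defines a nonzero map $\deg\colon H^{d,d}(Z;\Z)\to\Z$. It is compatible with passing to finer tropicalizations, by the Sturmfels--Tevelev multiplicity formula. The intersection pairing is $(a,b)\mapsto\deg(a\cup b)$.

\subsection{The limit over all tropicalizations}

The compact space $\Xan$ is the inverse limit of the spaces $Z$ \cite{Pay}. Put $\Omega^p=\varinjlim\pi^{-1}\Omega^p_Z$. Sheaf cohomology is continuous on inverse limits of compact Hausdorff spaces, so
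\begin{equation}\label{eq:limit}
\Ht^{p,q}(\bX;A)=H^q(\Xan,\Omega^p\otimes A).
\end{equation}

\subsection{Families, models and weights}\label{sec:models}

When we consider families, $K$ is the algebraic closure of $\C(t)$ in the field of Puiseux series. After replacing $t$ by a root, a family has a \emph{semistable model}. This is a smooth complex variety $\fX$, projective over a curve and with geometric generic fiber $\bX$, such that the zero divisor $\bY$ of $t$ is a single reduced fiber with simple normal crossings.

For $\bU\subseteq\fX$ open, let $V(\bU)\subseteq\Xan$ be the compact analytic domain of points which reduce into $\bU\cap\bY$. By \cite[Sections 4 and 5]{Ber94},
\begin{equation}\label{eq:nearby}
H^\bullet_{\et}(V(\bU),\Z/m)=H^\bullet_{\et}(\bU\cap\bY,R\Psi\,\Z/m).
\end{equation}
Every open cover of $\Xan$ is refined by a finite cover $\{V(\bU_i)\}$ coming from some semistable model. Indeed, it is refined by a finite cover by strictly affinoid domains, and these come from open subsets of an admissible blow-up of a given model \cite{BL}. The ideal of the center contains a power of $t$, so the blow-up is algebraic, and we apply semistable reduction to it.

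The group $\mathrm{Aut}(\C)$ acts on $K$ through the coefficients and preserves the valuation. Any finite collection of varieties, embeddings, functions and models is defined over the fixed field of $\Gamma=\mathrm{Aut}(\C/k_0)$, for some finitely generated field $k_0\subset\C$. We enlarge $k_0$ when needed. The group $\Gamma$ acts on all the cohomology groups above, and on \eqref{eq:nearby} it acts through the absolute Galois group of $k_0$. We can therefore use weights in the sense of Deligne. If the embeddings defining $Z$ are fixed by $\Gamma$, then so is every class pulled back from $H^{p,q}(Z;\Z)$.

\begin{lemma}\label{lem:mu}
Let $\mu^{p,q}$ be the multiplicity of $\Q_\ell(-p)$ among the composition factors of the $\Gamma$-module $H^{p+q}_{\et}(\bX,\Q_\ell)$. Then $\mu^{p,q}\leq h^{p,q}(\bX_t)$. If equality holds for all $p,q$, then $\bX$ is maximally degenerate.
\end{lemma}

\begin{proof}
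In both $\ell$-adic cohomology and Hodge theory, the graded pieces $\Gr^W_wH^n_{\lim}$ are computed by the weight spectral sequence \cite{RZ,PS}. Its first page consists of twisted cohomology groups of the closed strata of $\bY$, with restriction and Gysin maps as differentials, and it degenerates on the second page. Embed $k_0$ in a finite extension of $\Q_\ell$. The Hodge--Tate decomposition \cite{Fal} commutes with these differentials. Hence the Hodge--Tate multiplicities of the $\ell$-adic piece $\Gr^W_wH^n$ are the Hodge numbers of $\Gr^W_wH^n_{\lim}$. Since $\Q_\ell(-p)$ occurs only for $w=2p$,
\[
\mu^{p,q}\leq\dim\bigl(\Gr^W_{2p}H^{p+q}_{\lim}\bigr)^{p,p}\leq\dim\Gr_F^pH^{p+q}_{\lim}=h^{p,q}(\bX_t).
\]
If equality always holds, the pieces of type $(p,p)$ exhaust $H^\bullet_{\lim}$.
\end{proof}

\section{Tropical forms and Galois cohomology}

In this section $K$ is an arbitrary algebraically closed valued field, and $m$ and $\ell$ are invertible in $k$.

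\subsection{Tropical forms of a valued field}

Let $L$ be a complete valued extension of $K$, with maximal ideal $\mathfrak m_L$ and residue field $\tilde L$. Put
\[
T^1(L)=L^*/K^*(1+\mathfrak m_L).
\]
This is an extension of $\val(L^*)/\val(K^*)$ by $\tilde L^*/k^*$. Both groups are torsion free.

Let $M\subseteq T^1(L)$ be a finitely generated subgroup, and let $M_0=M\cap(\tilde L^*/k^*)$. A lift of $M_0$ to $\tilde L^*$ is a point of the torus $\Spec k[M_0]$. Its closure $\bR_M$ is well defined up to translation. Let $C_M\subseteq\Hom(M,\R)$ be the preimage of the fan $\trop(\bR_M)$.

If $M\subseteq M'$, then $C_{M'}$ maps onto $C_M$, because $\bR_{M'}$ dominates $\bR_M$ and $M_0=M\cap M_0'$. So we may call $\alpha\in\bigwedge^pT^1(L)$ \emph{null} if it vanishes on $C_M$ for one, equivalently every, $M$ with $\alpha\in\bigwedge^pM$. The null forms make up an ideal. We denote by $T^p(L)$ the quotient of $\bigwedge^pT^1(L)$ by the null forms.

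\begin{lemma}\label{lem:torsion}
Let $\bU$ be a smooth connected variety over $k$, and let $\varphi\colon\bU\to\Spec k[M]$ be a morphism to a torus. If $\alpha\in\bigwedge^pM$ vanishes on the tropicalization of the closure of $\varphi(\bU)$, then the class of $\alpha$ in $H^p_{\et}(\bU,\Z_\ell(p))$, given by cup products of Kummer classes, is torsion.
\end{lemma}

\begin{proof}
Pullback along an alteration is injective on the rational cohomology of $\bU$. By \cite{dJ} we may thus assume that $\bU$ is the complement of a simple normal crossing divisor $\bigcup\bD_i$ in a smooth projective variety. Let $v_i\in\Hom(M,\Z)$ be the order of vanishing along $\bD_i$. The residue of the class of $\alpha$ along a component of $\bD_{i_1}\cap\dots\cap\bD_{i_p}$ is $\pm\alpha(v_{i_1}\wedge\dots\wedge v_{i_p})$. It is zero, because the monomial valuations along this component show that the cone on $v_{i_1},\dots,v_{i_p}$ lies in the tropicalization.

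By Deligne's spectral sequence, the common kernel of these residues in $H^p(\bU,\Q_\ell(p))$ has negative weights. The class of $\alpha$ is invariant under the Galois group of a finitely generated field of definition, so it is rationally zero.
\end{proof}

We use the norm residue theorem of Rost and Voevodsky \cite{Voe}: for a field $F$ in which $m$ is invertible, the Galois symbol $K^M_p(F)/m\to H^p(F,\mu_m^{\otimes p})$ is bijective.

\begin{proposition}\label{prop:galois}
The Galois symbol induces an isomorphism $T^p(L)/m\cong H^p(L,\mu_m^{\otimes p})$.
\end{proposition}

\begin{proof}
The group $K^*(1+\mathfrak m_L)$ is $m$-divisible and contains $-1$, so the symbol is defined on $\bigwedge^pT^1(L)$. We first show that it kills a null form $\alpha\in\bigwedge^pM$. We may assume that $m$ is a power of $\ell$. Choose a basis $(e_i)$ of a complement of $M_0$ in $M$, and write $\alpha=\sum_I\alpha_I\wedge e_I$ with $\alpha_I\in\bigwedge^\bullet M_0$. Then each $\alpha_I$ vanishes on $\trop(\bR_M)$.

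Let $F=k(\bR_M)\subseteq\tilde L$, and let $j$ be the degree of $\alpha_I$. By Lemma~\ref{lem:torsion}, applied to the smooth locus of $\bR_M$, the symbol of $\alpha_I$ in $\varprojlim_nH^j(F,\mu_{\ell^n}^{\otimes j})$ is torsion. This group is torsion free. Indeed, the norm residue theorem makes the reduction maps on $H^{j-1}(F,\Z/\ell^n)$ surjective, so the maps $H^j(F,\Z/\ell^n)\to H^j(F,\Z/\ell^{n+a})$ given by multiplication by $\ell^a$ are injective. The symbol of $\alpha_I$ therefore vanishes over $F$ and over $\tilde L$. By inflation it vanishes over $L$.

Next, $f\wedge(1-f)$ is null for all $f\in L\smallsetminus\{0,1\}$. If $f$ and $1-f$ both have valuation zero, the corresponding $C_M$ has dimension at most one. Otherwise one of $f$, $1-f$ and $(1-f)/f$ is trivial in $T^1(L)$. We thus have maps
\[
K_p^M(L)/m\longrightarrow T^p(L)/m\longrightarrow H^p(L,\mu_m^{\otimes p}).
\]
The first is surjective and the composite is bijective, so both are bijective.
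\end{proof}

\subsection{The comparison theorem}

Let $\mathcal H(x)$ be the completed residue field of $x\in\Xan$. The next statement is a variant of Ducros's description of local tropicalizations \cite{Duc}.

\begin{proposition}\label{prop:stalk}
Evaluation at $x$ induces an isomorphism $\Omega^p_x\cong T^p(\mathcal H(x))$.
\end{proposition}

\begin{proof}
Fix a section $\gamma\mapsto\varpi^\gamma$ of the valuation of $K$. Let $Z$ be a tropicalization, and put $z=\pi(x)$ and $M=M(z)$. View $z$ as an element of $\Hom(M,\R)$, and let $M_0=z^{-1}(\val K^*)$. The residues of $\varpi^{-z(\chi)}\chi(x)$, for $\chi\in M_0$, give a point of $\Spec k[M_0]$. Let $\bR$ be its closure, and let $C\subseteq\Hom(M,\R)$ be the preimage of $\trop(\bR)$. By definition, $\alpha\in\bigwedge^pM$ becomes null in $\mathcal H(x)$ if and only if it vanishes on $C$.

We claim that $z+\varepsilon u\in Z$ for $u\in C$ and small $\varepsilon>0$. Take a tropical basis \cite[Section 2.6]{MS} for the intersection of $\bX$ with the torus orbit $\Spec K[M]$, and let $f$ be one of its elements. Up to a monomial, the initial form $\mathrm{in}_zf$ has exponents in $M_0$. It vanishes on $\bR$, since $f(x)=0$. So $u$ attains its minimum on the support of $\mathrm{in}_zf$ at least twice, and $z+\varepsilon u$ lies on the tropical hypersurface of $f$. This proves the claim. Forms vanishing on $Z$ near $z$ are therefore null, and the evaluation map is well defined.

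It is surjective: every element of $T^1(\mathcal H(x))$ is the value of a rational function invertible at $x$, and such a function is a ratio of two coordinates, both nonzero at $x$, of a suitable embedding.

For injectivity, choose a tropical basis $(\tilde g_j)$ of $\bR$. Lift each element, keeping its support, to $g_j=\sum_\chi c_{j,\chi}\varpi^{-z(\chi)}\chi$ with $\val c_{j,\chi}=0$. There is $\varepsilon>0$ with $\val g_j(x)>\varepsilon$ for all $j$. For $y$ near $x$, write $\val\chi(y)=z(\chi)+u(\chi)$. On a neighborhood of $x$ we have $\val g_j(y)>\varepsilon$, and $|u|<\varepsilon$ on the supports of the $g_j$. The minimum of $u$ on each support is then attained twice, so $u\in C$. This neighborhood contains the preimage of a neighborhood of the image of $x$ in some finer tropicalization $Z'$. A form which vanishes on $C$ pulls back to a form which vanishes on that part of $Z'$. It is thus zero in $\Omega^p_x$.
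\end{proof}

\begin{remark}\label{rem:intrinsic}
A section of $\Omega^p$ over an analytic domain $V\subseteq\Xan$ is consequently a family of elements of $T^p(\mathcal H(x))$, $x\in V$, given locally by a sum of wedges of invertible analytic functions. So $\Omega^p|_V$ depends only on the analytic space $V$, and is functorial in $V$.
\end{remark}

Let $\rho$ be the projection from the \'etale site of an analytic space to its underlying topological space.

\begin{theorem}\label{thm:comparison}
Let $\bX$ be any projective variety over $K$, and let $m$ be invertible in $k$. Then $\Omega^p/m\cong R^p\rho_*\mu_m^{\otimes p}$, and there is a natural multiplicative spectral sequence
\[
E_2^{q,p}=\Ht^{p,q}(\bX;\Z/m)(-p)\ \Longrightarrow\ H^{p+q}_{\et}(\bX,\Z/m).
\]
\end{theorem}

\begin{proof}
The stalk of $R^p\rho_*\mu_m^{\otimes p}$ at $x$ is $H^p(\mathcal H(x),\mu_m^{\otimes p})$ \cite[Proposition 4.2.4]{Ber93}. Cup products of Kummer classes send wedges of monomials to sections of this sheaf. By Propositions~\ref{prop:galois} and~\ref{prop:stalk}, this map factors through $\Omega^p/m$ and is bijective on stalks. The spectral sequence is the Leray spectral sequence of $\rho$. Its second page is given by \eqref{eq:limit}, and its abutment by the comparison of analytic and algebraic \'etale cohomology for proper varieties \cite[Section 7.1]{Ber93}.
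\end{proof}

\section{Weights of tropical classes}

From now on $\bX$ is a family of dimension $d$. We show that the differentials of the spectral sequence kill integral tropical classes, up to torsion.

\begin{lemma}\label{lem:tube}
Let $\bU$ be open in a semistable model, and let $V=V(\bU)$.
\begin{enumerate}
\item The weights of $H^p_{\et}(V,\Q_\ell)$ are at most $2p$.
\item Let $\alpha$ be a sum of wedges of $p$ rational functions invertible on $V$. If $\alpha$ is zero in $H^0(V,\Omega^p)$, then its class in $H^p_{\et}(V,\Z_\ell(p))$ is torsion.
\end{enumerate}
\end{lemma}

\begin{proof}
On an open stratum of $\bU\cap\bY$ of dimension $d-s$, the sheaf $R^j\Psi\,\Q_\ell$ is a sum of copies of $\Q_\ell(-j)$. The group $H^i_c$ of this stratum has weights at least $2(i-d+s)$. So $H_c^{2d-p}$ of the stratum with coefficients in $R\Psi\,\Q_\ell$ has weights at least $2(d-p+s)$. Now use \eqref{eq:nearby} and the self-duality of $R\Psi\,\Q_\ell$ \cite[Section 4]{Ill}. Taking all the strata gives (1). Taking those with $s\geq1$ shows that the cohomology of $R\Psi\,\Q_\ell$ in degree $p$, with supports in the singular locus of $\bU\cap\bY$, has weights at most $2p-2$.

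The class in (2) is $\Gamma$-invariant. It is therefore enough to show that it is rationally zero on each component $\bW$ of the smooth locus of $\bU\cap\bY$. Over $\bW$, each function occurring in $\alpha$ is a constant times a unit of the model. The class of $\alpha$ restricts to the class defined by the reductions of these units. The hypothesis, at the point of $V$ which reduces to the generic point of $\bW$, says that Lemma~\ref{lem:torsion} applies to these reductions.
\end{proof}

Define complexes
\[
P_p=R\varprojlim_n R\Gamma(\Xan,\tau_{\leq p}R\rho_*\Z/\ell^n),\qquad G_p=R\varprojlim_nR\Gamma(\Xan,\Omega^p/\ell^n).
\]
Then $P_{-1}=0$, the complex $P_d$ computes $H^\bullet_{\et}(\bX,\Z_\ell)$, and $G_p$ is the derived $\ell$-completion of $R\Gamma(\Xan,\Omega^p)$. Theorem~\ref{thm:comparison} gives $\Gamma$-equivariant long exact sequences
\begin{equation}\label{eq:les}
H^{p+q}(P_{p-1})(p)\to H^{p+q}(P_p)(p)\to H^q(G_p)\xrightarrow{\ \partial\ }H^{p+q+1}(P_{p-1})(p).
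\end{equation}
Let $L_p\subseteq H^\bullet_{\et}(\bX,\Q_\ell)$ be the subspace spanned by the image of $H^\bullet(P_p)$.

\begin{proposition}\label{prop:lift}
For every $a\in\Ht^{p,q}(\bX;\Z)$, the element $\partial a$ is torsion.
\end{proposition}

\begin{proof}
The class $a$ comes from some $Z$. There it is represented, on a finite open cover, by an alternating \v Cech cocycle whose components are constant forms. By Section~\ref{sec:models}, it is then represented by a cocycle $(\alpha_I)$ for a finite cover of $\Xan$ by domains $V_i=V(\bU_i)$. Each $\alpha_I$ is a sum of wedges of rational functions invertible on $V_I=\bigcap_{i\in I}V_i$. Apply Lemma~\ref{lem:tube}(2) to the components of the coboundary. For some integer $N>0$, the classes of $N\alpha_I$ in $H^p_{\et}(V_I,\Z_\ell(p))$ form a \v Cech cocycle $c$, which is $\Gamma$-invariant.

Let $B_j$ be the total \v Cech complex formed from the complexes $\tau_{\leq j}R\Gamma_{\et}(V_I,\Z_\ell)$. The obstruction to lifting $c$ to $H^{p+q}(B_p)(p)$ is an invariant element of $H^{p+q+1}(B_{p-1})(p)$. This is a finitely generated $\Z_\ell$-module, with weights at most $-2$ by Lemma~\ref{lem:tube}(1). So the obstruction is torsion, and a multiple of $c$ lifts.

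Sheaf cohomology satisfies descent for finite closed covers. The natural maps $\tau_{\leq p}R\Gamma_{\et}(V_I,\Z_\ell)\to R\Gamma(V_I,\tau_{\leq p}R\rho_*\Z/\ell^n)$ therefore give a map $B_p\to P_p$. It sends the lift to an element whose image in $H^q(G_p)$ is a positive multiple of $a$.
\end{proof}

We record how the filtration interacts with products. Only the term $p=q=d$ of the spectral sequence has total degree $2d$, and no differential meets it. Hence $H^{2d}_{\et}(\bX,\Z/\ell^n(d))=\Ht^{d,d}(\bX;\Z)/\ell^n$, and $\deg$ is a nonzero multiple of the $\ell$-adic trace. By multiplicativity, $L_p$ is orthogonal to $L_{d-p-1}$ for the Poincar\'e pairing. By Proposition~\ref{prop:lift} and \eqref{eq:les}, we get equivariant maps
\begin{equation}\label{eq:class}
\Ht^{p,q}(\bX;\Q)\longrightarrow\Gr^L_pH^{p+q}_{\et}(\bX,\Q_\ell)(p).
\end{equation}
They carry the intersection pairing to the Poincar\'e pairing, up to a nonzero scalar.

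\begin{theorem}\label{thm:bound}
Every tropicalization $Z$ of a family $\bX$ satisfies $r^{p,q}(Z)\leq h^{p,q}(\bX_t)$. If equality holds for all $p,q$, then $\bX$ is maximally degenerate.
\end{theorem}

\begin{proof}
The image of $H^{p,q}(Z;\Q)$ under \eqref{eq:class} spans a space of dimension at least $r^{p,q}(Z)$, on which $\Gamma$ acts trivially. So $r^{p,q}(Z)\leq\mu^{p,q}$, and Lemma~\ref{lem:mu} applies.
\end{proof}

\section{Semistable models}

In this section we bound the torsion for maximally degenerate families, by comparing $\Omega^p$ with a sheaf on a model. Sheaves on complex varieties are taken in the Nisnevich topology, and we omit Tate twists of finite coefficients.

\subsection{Sheaves of symbols}

On smooth complex varieties, let $\mathcal H^p(A)$ be the sheaf associated with singular cohomology with coefficients in $A$. Let $\cK_p$ be the image of the Milnor $K$-theory sheaf in $\mathcal H^p(\Z)$. We use the following known facts.
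\begin{itemize}
\item The graded sheaf $\cK$ is the image of a map of homotopy modules, so it is a homotopy module \cite{Deg}. Thus $\cK_p$ is a sheaf with transfers, its cohomology is homotopy invariant, and a smooth divisor $\bD\subset\bW$ gives a long exact sequence
\[
H^q(\bW,\cK_p)\to H^q(\bW\smallsetminus\bD,\cK_p)\to H^q(\bD,\cK_{p-1})\to H^{q+1}(\bW,\cK_p).
\]
\item The ring $\cK$ is locally generated by classes of units \cite{Ker}. Constants have class zero, so $f\cdot f=0$ for every unit $f$.
\item The sheaf $\cK_p$ is torsion free and $\cK_p/m=\mathcal H^p(\Z/m)$. Indeed, $\mathcal H^p(\Z)$ is torsion free, and the Milnor sheaf modulo $m$ is $\mathcal H^p(\Z/m)$ \cite{CTV,Ker}.
\end{itemize}

A \emph{semistable pair} $(\bU,t)$ is a smooth quasi-projective complex variety with a function whose zero divisor $\bY=\bigcup\bY_i$ is reduced with simple normal crossings. Let $j$ be the inclusion of $\bU\smallsetminus\bY$, and let $\cK'$ be the kernel of the restriction $\cK\to\bigoplus_i\cK_{\bY_i}$. Define graded sheaves supported on $\bY$ by
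\[
\cL=j_*\cK/\cK',\qquad\cS=\cL/(t\cdot\cL).
\]
They play the roles of the absolute and relative logarithmic forms in Steenbrink's theory. A polyhedral counterpart appears in \cite{Mik26}.

\begin{lemma}\label{lem:local}
Multiplication by $t$ is well defined on $\cL$, the sheaves $\cS^p$ are torsion free, and there are exact sequences
\begin{equation}\label{eq:wang}
0\to\cS^{p-1}\xrightarrow{\ t\ }\cL^p\to\cS^p\to0.
\end{equation}
If $\cK_{\bY^\bullet}$ denotes the complex $\bigoplus\cK_{\bY_i}\to\bigoplus\cK_{\bY_i\cap\bY_{i'}}\to\cdots$, there is an exact triangle
\begin{equation}\label{eq:link}
\cK\to Rj_*\cK\oplus\cK_{\bY^\bullet}\to\cL.
\end{equation}
\end{lemma}

\begin{proof}
Consider a point on exactly $s+1$ components of $\bY$. Its henselian local ring $O$ is isomorphic to that of $\bW\times\A^{s+1}$ at a point $(w,0)$, with $\bW$ smooth and $t=x_0\cdots x_s$. Setting $x_i=0$ defines commuting idempotent endomorphisms $e_i$ of $O$. Hence $\cK(O)=\bigoplus_J\cK^J$, where $J$ runs over the subsets of $[s]=\{0,\dots,s\}$, and $e_i$ acts on $\cK^J$ by $0$ for $i\in J$ and by $1$ otherwise. The stalk of $\cK'$ is $\cK^{[s]}$.

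The $e_i$ split the long exact sequences of the divisors $x_i=0$. By induction on $s$, we get $R^qj_*\cK=0$ for $q>0$, and
\[
\cK(O[1/t])=\bigoplus_JA_J,\qquad A_J=\bigoplus_{I\cap J=\emptyset}x_I\cdot\cK^J,
\]
where $x_I$ is the product of the classes of the $x_i$, $i\in I$. The contribution of $\cK^J$ to the stalk of $\cK_{\bY^\bullet}$ is $\cK^J$ tensored with the cochain complex of the simplex on $[s]\smallsetminus J$. So $\cK_{\bY^\bullet}$ resolves $\cK/\cK'$, which gives \eqref{eq:link}.

Let $a\in\cK^J$ and $i\in J$. The residue of $x_i\cdot a$ along $x_i=0$ vanishes, so $x_i\cdot a\in\cK(O)$. Its restriction to $x_i=0$ is the residue of $x_i\cdot x_i\cdot a=0$. The other idempotents commute with multiplication by $x_i$. Hence $x_i\cdot a\in\cK^J$. Each $A_J$ is thus stable under all the $x_i$, and so under the class of $t$, which is their sum.

The stalk of $\cL$ is the sum of the $A_J$ with $J\neq[s]$. For such a $J$, pick $i\notin J$, and let $A'$ be the sum of the terms of $A_J$ with $i\notin I$. Then $A_J=A'\oplus x_i\cdot A'$, and $A'$ is stable under the other coordinates. So $t$ is injective on $A'$ and $A_J=A'\oplus t\cdot A'$. This proves \eqref{eq:wang} and the absence of torsion.
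\end{proof}

\subsection{Comparison with tropical forms}

For a semistable pair, let $V(\bU)$ be the generic fiber, over the completion of $K$, of the $t$-adic completion of $\bU$. It is a compact domain in the analytification of a projective variety. Using Remark~\ref{rem:intrinsic}, put
\[
\cE^p(\bU)=R\Gamma(V(\bU),\Omega^p).
\]
This functor satisfies Nisnevich descent. Indeed, for $\bD\subseteq\bU$ closed, the fiber of $\cE^p(\bU)\to\cE^p(\bU\smallsetminus\bD)$ is the compactly supported cohomology of the open tube over $\bD\cap\bY$. That tube depends only on the formal completion along $\bD\cap\bY$ \cite[Section 1]{Ber96}.

A sum $\alpha$ of wedges of units of $\bU\smallsetminus\bY$ defines a section of $\Omega^p$ on $V(\bU)$. This section is zero in each of the following cases.
\begin{itemize}
\item The class of $\alpha$ in $\cK_p$ is zero. Then its iterated residues on a normal crossing compactification vanish. So $\alpha$ vanishes on the tropical fan of $\bU\smallsetminus\bY$, which contains the tropicalization of the generic fiber.
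\item The entries of $\alpha$ are units on $\bU$, and its class lies in $\cK'$. Then $\alpha$ vanishes on the tropical fan of each $\bY_i$ for the same reason. So it is null at each point which reduces into $\bY_i$.
\item The form $\alpha$ is divisible by $t$, which is a constant on $V(\bU)$.
\end{itemize}
We obtain a morphism $\theta\colon\cS^p\to\cE^p$ of complexes of sheaves on $\bU$.

\begin{lemma}\label{lem:annulus}
Let $f\colon V'\to V$ be a morphism of compact domains as above. If its fibers are closed unit discs, then $Rf_*(\Omega^p/\ell)=\Omega^p/\ell$. If they are closed annuli $r\leq|x|\leq1$ for a given function $x$ on $V'$, then $Rf_*(\Omega^p/\ell)=\Omega^p/\ell\oplus x\wedge\Omega^{p-1}/\ell$.
\end{lemma}

\begin{proof}
By topological proper base change it is enough to treat one fiber $A$, over a field $L$. On it $\Omega^p/\ell=R^p\rho_*\F_\ell$. The \'etale cohomology of $A$ is free over $H^\bullet(L,\F_\ell)$, with basis $\{1\}$ or $\{1,x\}$ respectively. It injects into the cohomology of $\mathcal H(\eta)$, where $\eta$ is the Gauss point of radius one. To see this, recall that the cohomology of a henselian field of residue characteristic zero containing $\mu_\ell$ is free over that of its residue field, on the products of distinct elements of a basis of the value group modulo $\ell$ \cite{Wad}. The field $\mathcal H(\eta)$ has the value group of $L$ and residue field $\tilde L(x)$.

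The space $A$ has cohomological dimension at most one, so we have exact sequences
\[
0\to H^1(A,R^{p-1}\rho_*\F_\ell)\to H^p_{\et}(A,\F_\ell)\to H^0(A,R^p\rho_*\F_\ell)\to0.
\]
By the injectivity just noted, the left term vanishes for every $p$.
\end{proof}

\begin{proposition}\label{prop:theta}
For every semistable pair and every $m$, the map $\theta\otimes^L\Z/m$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
We may take $m=\ell$ prime. Let $\bW$ be smooth, and let $\bW^h$ be its henselization at a point $w$. Cohomology over $\bW^h$ means the limit over Nisnevich neighborhoods of $w$. We first compare the sections of the two sides over $\bW^h\times\A^{s+1}$, with $t=x_0\cdots x_s$.

By homotopy invariance, $\cK$ and $\cK_{\bY^\bullet}$ have the same cohomology there. By \eqref{eq:link}, the cohomology of $\cL$ is that of $\cK$ on $\bW^h\times\mathbb G_m^{s+1}$. This is $\cK(\bW^h)\otimes\bigwedge(x_0,\dots,x_s)$, in cohomological degree zero. By \eqref{eq:wang} and induction on $p$,
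\begin{equation}\label{eq:sections}
R\Gamma(\bW^h\times\A^{s+1},\cS)=\cK(\bW^h)\otimes\textstyle\bigwedge(x_1,\dots,x_s).
\end{equation}

For the other side, start with $s=0$. The functor $\bW\mapsto R\Gamma(V(\bW\times\A^1),\Omega^p/\ell)$ satisfies Nisnevich descent, and it is homotopy invariant by the first case of Lemma~\ref{lem:annulus}. For any such functor, the cohomology of a local ring injects into that of its fraction field \cite[Section 5]{CTHK}. The domains attached to the dense open subsets of a connected $\bW$ intersect in a single point, which has no higher cohomology. So the value at $\bW^h$ is concentrated in degree zero, for every $p$. By the Leray spectral sequence of $\rho$ and \eqref{eq:nearby}, it equals $H^p_{\et}(\bW^h,\F_\ell)=\cK_p(\bW^h)/\ell$.

For general $s$, the domain $V(\bW\times\A^{s+1})$ is the product of $V(\bW\times\A^1)$ with the domain defined by $|x_1|,\dots,|x_s|\leq1$ and $|x_1\cdots x_s|\geq|t|$. Forgetting the coordinates one at a time gives maps whose fibers are closed annuli. By Lemma~\ref{lem:annulus}, the sections of $\cE/\ell$ over $\bW^h\times\A^{s+1}$ are the reduction of \eqref{eq:sections} modulo $\ell$. All these identifications preserve symbols, so $\theta/\ell$ is an isomorphism on these sections.

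Let $Q$ be the cone of $\theta/\ell$. It vanishes off $\bY$. We show by induction on $s$ that its stalk vanishes at a point on exactly $s+1$ components. We may assume that the point is $(w,0)\in\bW\times\A^{s+1}$. By induction $Q$ is supported on $\bW\times\{0\}$. Its stalk is therefore $R\Gamma(\bW^h\times\A^{s+1},Q)$, which we have just shown to be zero.
\end{proof}

\subsection{Bounding the torsion}

Call an abelian group $H$ \emph{almost finitely generated} if $NH$ is finitely generated for some integer $N>0$. These groups are stable under subgroups, quotients and extensions. Their torsion has finite exponent, and they have no nonzero divisible subgroup.

\begin{proposition}\label{prop:converse}
If $\bX$ is maximally degenerate and has a semistable model $\fX$ satisfying {\rm(H)}, then the torsion of $\Ht^{\bullet,\bullet}(\bX;\Z)$ has finite exponent.
\end{proposition}

\begin{proof}
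We work in Voevodsky's category of effective geometric motives over $\C$ \cite{MVW}. Represent $M(\bY)$ by the complex of its closed strata, and define the motive $M$ of the link of $\bY$ by the triangle
\[
M\to M(\fX\smallsetminus\bY)\oplus M(\bY)\to M(\fX).
\]
By \eqref{eq:link}, $H^q(\fX,\cL^p)=\Hom(M,\cK_p[q])$.

We claim that $M_\Q$ lies in the thick subcategory generated by the Tate motives. The cohomology groups of $M$ are extensions of kernels by cokernels of the maps $H^n_{\bY}(\fX)\to H^n(\bY)$. By the Clemens--Schmid sequence \cite[Chapter 11]{PS}, these kernels and cokernels are subquotients of twists of $H^\bullet_{\lim}$. So the cohomology of $M$ is Hodge--Tate.

Let $\mathcal C$ be the category of summands of sums of nonnegative twists of the rational Chow motives of the closed strata. By the Gysin triangles, $M_\Q$ lies in the thick subcategory generated by $\mathcal C$. Its weight complex \cite{Bon} is thus a bounded complex in $\mathcal C$. By finite dimensionality, the homologically trivial endomorphisms of any object of $\mathcal C$ form a nilpotent ideal \cite{Kim05}. By the Hodge conjecture in (H), the category $\mathcal C$ modulo homological equivalence is a full subcategory, closed under summands, of the semisimple category of sums of polarizable pure Hodge structures.

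After removing contractible summands, we may therefore assume that all differentials of the weight complex are homologically trivial. Its terms then realize to the weight graded pieces of the cohomology of $M$. These are sums of Tate structures, so the terms are sums of Tate motives, again by fullness and nilpotence. The quotient by the Tate motives carries a bounded weight structure, and its weight complex functor is conservative \cite[Sections 3.3 and 8.1]{Bon}. Hence $M_\Q$ is zero in the quotient, which proves the claim.

The geometric motives $E$ for which all the groups $\Hom(E,\cK_p[q])$ are almost finitely generated form a thick subcategory. It contains the Tate motives, since $\cK(\C)=\Z$, and it contains the motives killed by a positive integer. The quotient of the integral category by the latter motives embeds fully in the rational category. So this subcategory contains $M$. By \eqref{eq:wang} and induction on $p$, the groups $H^q(\fX,\cS^p)$ are almost finitely generated.

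By Proposition~\ref{prop:theta}, the cohomology groups of the cone of $R\Gamma(\fX,\cS^p)\to R\Gamma(\Xan,\Omega^p)$ are $\Q$-vector spaces. Their boundary maps to $H^\bullet(\fX,\cS^p)$ have divisible image, hence vanish. Thus $H^q(\fX,\cS^p)$ is a subgroup of $\Ht^{p,q}(\bX;\Z)$ with torsion free quotient, and the two groups have the same torsion.
\end{proof}

\section{Proof of the main theorem}

\begin{theorem}\label{thm:main}
For a family $\bX$ of dimension $d$, consider the following statements.
\begin{enumerate}
\item The torsion subgroup of $\Ht^{\bullet,\bullet}(\bX;\Z)$ has finite exponent.
\item For some prime $\ell$, its $\ell$-primary part has finite exponent.
\item Some tropicalization $Z$ satisfies $r^{p,q}(Z)=h^{p,q}(\bX_t)$ for all $p,q$.
\item The family is maximally degenerate.
\end{enumerate}
Then $(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)$. The four statements are equivalent if $d\leq2$, and for any $d$ if some semistable model satisfies {\rm(H)}. If $\Ht^{\bullet,\bullet}(\bX;\Z)$ has no $\ell$-torsion, then $\dim\Ht^{p,q}(\bX;\F_\ell)=h^{p,q}(\bX_t)$ for all $p,q$.
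\end{theorem}

\begin{proof}
The implication $(1)\Rightarrow(2)$ is clear, and $(3)\Rightarrow(4)$ is Theorem~\ref{thm:bound}.

Assume (2), and write $H^{p,q}=\Ht^{p,q}(\bX;\Z)$. Since the $\ell$-primary torsion is bounded, $H^q(G_p)$ is the ordinary completion $\widehat H^{p,q}=\varprojlim H^{p,q}/\ell^n$, and its torsion is bounded too.

We show by induction on $p$ that $H^\bullet(P_p)$ has bounded torsion, and that the maps $\partial$ in \eqref{eq:les} are killed by a power of $\ell$. Suppose that $\ell^b$ kills the torsion of $H^\bullet(P_{p-1})$. This group is derived complete with bounded torsion, so it is $\ell$-adically separated. By Proposition~\ref{prop:lift}, the map $\ell^b\partial$ vanishes on the image of $H^{p,q}$. That image surjects onto $\widehat H^{p,q}/\ell^n$ for all $n$, so $\ell^b\partial=0$. Now $H^\bullet(P_p)$ is an extension of a subgroup of $\widehat H^{p,\bullet}$ by the quotient of $H^\bullet(P_{p-1})$ by a torsion subgroup. Its torsion is bounded, which completes the induction.

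After inverting $\ell$, the sequences \eqref{eq:les} thus become short exact, and
\[
\Gr^L_pH^{p+q}_{\et}(\bX,\Q_\ell)(p)=\widehat H^{p,q}[1/\ell].
\]
The quotient of $\widehat H^{p,q}$ by its torsion is then complete, torsion free and of finite rank. It is therefore a finitely generated $\Z_\ell$-module, and by Nakayama's lemma it is generated by finitely many elements of $H^{p,q}$. Choose one tropicalization $Z$ from which these elements come, for all $p,q$, and shrink $\Gamma$ so that it fixes them. Then $\Gr^L_pH^{p+q}$ is a sum of $\mu^{p,q}$ copies of $\Q_\ell(-p)$. The $\mu^{p,q}$ add up to the Betti numbers, so $\mu^{p,q}=h^{p,q}(\bX_t)$ by Lemma~\ref{lem:mu}.

The subspaces $L_p$ and $L_{d-p-1}$ are orthogonal. They have complementary dimensions, because $h^{p,q}=h^{d-p,d-q}$. The Poincar\'e pairing between $\Gr^L_p$ and $\Gr^L_{d-p}$ is therefore perfect. Both spaces are spanned by classes from $Z$, so \eqref{eq:class} gives $r^{p,q}(Z)=h^{p,q}(\bX_t)$. This proves (3). If there is no $\ell$-torsion, then $\widehat H^{p,q}$ is free of rank $h^{p,q}(\bX_t)$ and $\Ht^{p,q}(\bX;\F_\ell)=\widehat H^{p,q}/\ell$, which gives the last assertion.

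Under (H), the implication $(4)\Rightarrow(1)$ is Proposition~\ref{prop:converse}. It remains to check (H) when $d\leq2$ and (4) holds. Condition (H) is satisfied whenever the motive of each closed stratum is a sum of Tate motives and twists of motives $h^1$ of abelian varieties. Indeed, these motives are finite dimensional, and the morphisms between their Hodge structures come from scalars and from homomorphisms of abelian varieties. This covers points and curves.

Let $d=2$. In Steenbrink's spectral sequence, the two terms adjacent to the one containing $H^2(\bY_i)$ are built from $H^0$ and $H^2$ of the double curves, so they are of Tate type. Hence $H^{2,0}(\bY_i)$ survives to $\Gr^W_2H^2_{\lim}$, and (4) gives $p_g(\bY_i)=0$. Bloch's conjecture \cite{BKL,OAI} states that the Albanese map of such a surface is bijective on classes of zero-cycles of degree zero. The transcendental motive of $\bY_i$ is then zero \cite{KMP}, and its motive has the required form.
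\end{proof}

\section{Discussions}

\subsection{Examples}

\subsubsection{A plane cubic}
The smooth cubic with affine equation $az_1^2+bz_2+cz_1z_2^2=0$ is given in \cite[Section 8.1]{AAPS} as a curve whose first cohomology is missed by its tropicalization $Z$. The rays of $Z$ are $(1,2)$, $(1,-1)$ and $(-2,-1)$ in the minimum convention. They span a sublattice of index three, so
\[
H^{1,1}(Z;\Z)=\Z\oplus\Z/3,\qquad H^{1,0}(Z;\Z/3)=\Z/3.
\]
The second group is generated by $z_1z_2$, whose divisor has the form $3P-3Q$. Under Theorem~\ref{thm:comparison} it maps to the class of the \'etale cover defined by $(z_1z_2)^{1/3}$. Finer tropicalizations supply the other classes. For any curve of genus $g$ with good reduction, $\Xan$ is contractible and the theorem gives $\Ht^{1,0}(\bX;\Z/m)\cong(\Z/m)^{2g}$.

\subsubsection{Constant families}
For the constant family with fiber $\bY$, the sheaf $\cS^p$ is $\cK_p$ on $\bY$. Proposition~\ref{prop:theta} gives
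\[
\Ht^{p,q}(\bX;\Z/m)=H^q(\bY,\mathcal H^p(\Z/m)).
\]
By \cite{BO}, this is unramified cohomology for $q=0$, and $\CH^p(\bY)/m$ for $q=p$. Totaro proved that $\CH^2(\bY)/\ell$ is infinite for every $\ell$ when $\bY$ is a very general principally polarized abelian threefold \cite{Tot}. So the spectral sequence of Theorem~\ref{thm:comparison} cannot in general be replaced by an isomorphism.

\subsection{The Hodge conjecture}

Some input on algebraic cycles is unavoidable in the converse part of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:hodge}
Let $\bY$ be a smooth complex projective variety with $h^{p,q}(\bY)=0$ for $p\neq q$, so that the constant family $\bX$ with fiber $\bY$ satisfies {\rm(4)}. If $\bX$ satisfies {\rm(1)}, {\rm(2)} or {\rm(3)}, then the Hodge conjecture holds for $\bY$.
\end{proposition}

\begin{proof}
In each case (3) holds, so $L_p$ contains all of $H^{2p}_{\et}(\bX,\Q_\ell)$ by \eqref{eq:class}. By Proposition~\ref{prop:theta}, the direct image on $\bY$ of each $R^j\rho_*\Z/m$ is the sheaf $\mathcal H^j(\Z/m)$ in degree zero. This direct image therefore commutes with the truncations of $R\rho_*\Z/m$. By \cite{BO}, we get $H^{2p}(\Xan,\tau_{\leq p}R\rho_*\Z/m)=\CH^p(\bY)/m$, and its map to \'etale cohomology is the cycle class map. A subgroup of finite index in $H^{2p}(\bY,\Z_\ell)$ is thus algebraic modulo $\ell^n$ for every $n$. It lies in the $\Z_\ell$-span of the algebraic classes, since that span is closed.
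\end{proof}

\subsection{Pure strata}

The second half of the question in \cite[Section 8.4]{AAPS} asks whether the families whose open strata have pure Hodge--Tate cohomology are those covered by \cite[Theorem 7.1]{AAPS}. If any weight is allowed, the answer is no.

Take the constant family whose fiber $\bY$ is a fake projective plane. Its only stratum has the rational cohomology of the projective plane. Since $\bY$ is not ruled, every semistable model has a component birational to $\bY$. If the open stratum of that component were wundersch\"on, its boundary curves would be rational \cite[Section 2.5]{AAPS}. The ball quotient $\bY$ has no rational curves, so the morphism to $\bY$ would contract the boundary. All units on the stratum would then be constant, which is impossible for a surface in a torus. This family nevertheless satisfies all four statements of Theorem~\ref{thm:main}.

If purity means that $H^k$ has weight $2k$, we do not settle that question. In this case the closed strata have algebraic cohomology, so (H) reduces to Kimura's conjecture for them.

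\end{document}
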